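# The edge of the spectrum of a heavy-tailed random matrix and the genealogy of a solvable population model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an $N\times N$ matrix with i.i.d. complex entries whose modulus has tail $t^{-\alpha}$, $0<\alpha<2$. We show that near the circle of radius $(N\log N)^{1/\alpha}$, on the relative scale $1/\log N$, the eigenvalues converge to a point process that depends only on $\alpha$. This answers a question of Bordenave, Chafaï and García-Zelada, under a second-order condition on the tail and, for $\alpha\ge1$, a centering condition on the phases. The limit is the zero set of a random determinant built on an inhomogeneous continuum random tree. The real parts of its points are bounded above if and only if $\alpha<1$. The proof rests on an exact solution of the Brunet–Derrida population model with frozen Gumbel disorder.

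## 1. Introduction

A basic question about a large random matrix is how its outermost eigenvalues are arranged. Let $X=(X_{ij})_{i,j\le N}$ have i.i.d. complex entries. If they are centered with unit variance, the spectral radius $\rho(X)$ is equivalent to $\sqrt N$ in probability [6]. Under stronger moment assumptions, the local statistics near the circle of radius $\sqrt N$ are those of the Ginibre ensemble [9], and $\rho(X)$ has Gumbel fluctuations in the complex case [10].

Much less is known when the entries have tail index $\alpha<2$. Bordenave, Caputo and Chafaï [4] proved, under regularity assumptions, that the empirical spectral measure of $N^{-1/\alpha}X$ converges to a law with unbounded support. This limit does not locate the edge, but its tail led the authors of [5] to suggest the scale $N^{1/\alpha}(\log N)^{1/\alpha+o(1)}$. Bordenave, Chafaï and García-Zelada [6, Section 1.1.7] state as an open problem the analysis of the limiting point process at the edge and of its universality. The question is recalled in the recent work of Heiny and Louvaris [14, Section 2.4].

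We approach it through a population model. In the model of Brunet and Derrida [7], $N$ fitnesses evolve by
$$y_i(t+1)=\max_{j\le N}\{y_j(t)+\xi_{ij}(t+1)\}.$$
For i.i.d. Gumbel disorder the model is solvable [7, 11]. Cortines [12] showed that its genealogy is then that of a Wright–Fisher model, in which each individual chooses parent $j$ with probability
$$\eta_j=\mathcal E_j^{-1}\Big/\sum_{k\le N}\mathcal E_k^{-1},\tag{1.1}$$
where the $\mathcal E_k$ are independent standard exponential variables. Lineages merge after a number of generations of order $\log N$.

The variables $\alpha\log|X_{ij}|$ have Gumbel-like tails, so $X$ defines such a model, with the *same* disorder in every generation. We show that the description (1.1) survives this freezing. It identifies the cycles, of length of order $\log N$, that govern the characteristic polynomial at the edge.

We make two assumptions. First, for some $\alpha\in(0,2)$ and $\varepsilon_0>0$,
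$$\mathbb P(|X_{11}|>t)=t^{-\alpha}\bigl(1+O(t^{-\varepsilon_0})\bigr),\qquad t\to\infty.\tag{1.2}$$
A constant factor in the tail can be removed by scaling. Second,
$$\text{either }\alpha<1,\qquad\text{or the conditional law of }X_{11}\text{ given }|X_{11}|\text{ is centered.}\tag{1.3}$$
Symmetric stable laws are covered, as are Pareto laws with arbitrary phases when $\alpha<1$. No density is required.

Put $L=\log N$ and $r_N=(NL)^{1/\alpha}$. For an angle $\theta$, we observe the eigenvalues $\mu$ of $X$, with multiplicity, through
$$\Xi_N=\sum_{\mu}\delta_{\alpha L(e^{-\mathrm i\theta}\mu/r_N-1)}.$$
We also set
$$z(w)=r_N^{-1}e^{-\mathrm i\theta}e^{-w/(\alpha L)},\qquad \zeta_N(w)=\det(\mathrm{Id}-z(w)X),\qquad w\in\mathbb C .$$
In Section 2.2 we construct a random entire function $\zeta_\alpha$ whose law depends only on $\alpha$. Let $\Xi_\alpha$ be the point process of its zeros.

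**Theorem 1.1.** *Assume (1.2) and (1.3), and let $\theta$ be uniform on $[0,2\pi)$ and independent of $X$. Then $\zeta_N\to\zeta_\alpha$ in law for the topology of locally uniform convergence, and $\Xi_N\to\Xi_\alpha$ in law for the vague topology.*

*The same holds for a deterministic $\theta$ in each of the following cases:*

(i) *the law of $X_{11}$ is rotation invariant;*

(ii) *$\theta/\pi$ is irrational, and $X_{11}$ is either real and symmetric, or non-negative with $\alpha<1$.*

The second theorem shows that this window is the edge of the spectrum, and that the limit changes its nature at $\alpha=1$.

**Theorem 1.2.** *Assume (1.2) and (1.3).*

(a) *Let $n_N(s)$ be the number of eigenvalues with $|\mu|^\alpha\ge N(\log N+s)$. For each $s\in\mathbb R$, the sequence $n_N(s)/\log N$ is tight. Moreover, for every $\varepsilon>0$,*
$$\lim_{s\to\infty}\limsup_{N\to\infty}\mathbb P\bigl(n_N(s)>\varepsilon\log N\bigr)=0.$$

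(b) *The law of $\Xi_\alpha$ is invariant under vertical translations, and $\Xi_\alpha$ a.s. has infinitely many points.*

(c) *If $\alpha<1$, then a.s. $\zeta_\alpha$ is an everywhere absolutely convergent Dirichlet series, hence almost periodic in vertical strips. The real parts of its zeros are bounded above.*

(d) *If $1\le\alpha<2$, then a.s. the real parts of the zeros are unbounded above. Consequently, $\rho(X)^\alpha/N-\log N\to+\infty$ in probability.*

We do not treat $\alpha=2$, general slowly varying corrections to (1.2), or uncentered phases when $\alpha\geq 1$.

The use of $\det(\mathrm{Id}-zX)$ and of the orthogonality of its monomials comes from [6]; Coste [13] applied this method to sparse matrices. In those works the limit is determined by cycles of bounded length. Here the relevant cycles have diverging length and overlap, so their joint geometry must be found. Scaling a matrix by its max-plus eigenvector is classical [2], and the trees that we use are those of Camarri and Pitman [8] and Aldous and Pitman [1]. What links them to $X$ is Proposition 3.1, a frozen-disorder counterpart of [12, Proposition 3.1].

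Section 2 presents the trees and defines $\zeta_\alpha$. Section 3 solves the frozen model and couples it with $X$. The theorems are proved in Sections 4 and 5, and two technical lemmas in the appendices.

## 2. Random trees

In a rooted tree, $h(v)$ denotes the distance from $v$ to the root. We write $v\preceq u$, and call $v$ an ancestor of $u$, if $v$ lies on the path from $u$ to the root, endpoints included.

### 2.1. Birthday trees

Let $\eta$ be a probability vector on $[N]=\{1,\dots,N\}$ with positive entries, and let $J_0,J_1,\dots$ be i.i.d. with law $\eta$. A time $n$ is a *repeat* if $J_n\in\{J_0,\dots,J_{n-1}\}$. Denote the repeats by $R^N_1<R^N_2<\cdots$, and put $R_0^N=-1$.

The tree $\tau$ on $[N]$ has root $J_0$. Whenever $n\ge1$ is not a repeat, $J_{n-1}$ is the parent of $J_n$. The $m$th *branch* is the possibly empty set $\{J_n:R^N_{m-1}<n<R^N_m\}$, and we put $u^N_m=J_{R^N_m-1}$. The branches partition $[N]$, and the first $m$ of them consist exactly of the ancestors of $u^N_1,\dots,u^N_m$.

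**Theorem 2.1** (Camarri and Pitman [8]). *The probability that $\tau$ equals a given rooted tree on $[N]$ is $\prod_{i\ne\mathrm{root}}\eta_{\mathrm{parent}(i)}$. The vertices $u^N_1,u^N_2,\dots$ are i.i.d. with law $\eta$ and independent of $\tau$.*

Let $f(i)$ be the parent of $i$ for $i\neq J_0$, and let $f(J_0)=u_1^N$. The map $f$ has exactly one cycle. Any vertex of that cycle could have been the root. Hence, for a map $\varphi$ with a single cycle, of length $k$,
$$\mathbb P(f=\varphi)=k\prod_{i\le N}\eta_{\varphi(i)}.\tag{2.1}$$

**Lemma 2.2.** *Let $\sigma$ be a permutation of $V\subset[N]$, and let $D\subset V$. With $\mathcal C$ running over the cycles of $\sigma$,*
$$\mathbb P(f=\sigma\text{ on }D)\le\prod_{i\in D}\eta_{\sigma(i)}\prod_{\mathcal C}\bigl(\mathbf 1_{\{\mathcal C\not\subset D\}}+|\mathcal C|\,\eta(\mathcal C)\bigr).$$

*Proof.* Suppose that $D'\subset V$ contains no cycle of $\sigma$. The edges $(i,\sigma(i))$, $i\in D'$, form a forest on $[N]$ with roots $[N]\setminus D'$. Let $V_b$ be the component with root $b$. Contract the components and apply the weighted Cayley formula. This shows that $\tau$ contains the forest and has root $b$ with probability $\eta(V_b)\prod_{i\in D'}\eta_{\sigma(i)}$.

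Now suppose that $f=\sigma$ on $D$. If $J_0\notin D$, then $D$ contains no cycle, and summing over $b\notin D$ gives the probability $\prod_{i\in D}\eta_{\sigma(i)}$.

If $J_0=b\in D\cap\mathcal C$, then $D$ contains no cycle other than possibly $\mathcal C$. Take $D'=D\setminus\{b\}$, for which $V_b\subset\mathcal C$. Since we also need $u_1^N=\sigma(b)$, this case has probability at most $\eta(\mathcal C)\prod_{i\in D}\eta_{\sigma(i)}$.

After summing over $b\in\mathcal C$, these bounds are distinct terms in the expansion of the stated product. ∎

### 2.2. The limit process

The construction has four steps, none of which involves $\alpha$.

1. Let $x_1>x_2>\cdots$ be the points of a Poisson process of intensity $x^{-2}dx$ on $(0,\infty)$. Then $\sum x_i=\infty$ and $\sum x_i^2<\infty$ a.s. With $\gamma$ denoting Euler's constant, put
$$\Lambda=\lim_{\varepsilon\downarrow0}\Bigl(\sum_{x_i>\varepsilon}x_i+\log\varepsilon\Bigr)-\gamma .$$

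2. Given $(x_i)$, take independent Poisson processes of rates $x_i$ on $(0,\infty)$. Every point other than the first of its process is a repeat. Let $R_1<R_2<\cdots$ be the repeats, and let $R_m^*$ be the first point of the process containing $R_m$. The first branch is $[0,R_1]$, rooted at $0$. The $(m+1)$th branch is $(R_m,R_{m+1}]$, attached by its left end to $R_m^*$. The right end of the $m$th branch is the leaf $u_m$. This is the inhomogeneous continuum random tree of [1, 8].

3. Independently, take a Poisson process of points $(t,y)\in(0,\infty)^2$ of intensity $dt\,y^{-1}e^{-y}dy$. Each point emits *arcs* with source $t$, whose weights form a Poisson process of intensity $y\,a^{-2}da$ on $(0,1)$.

4. The $k$th heaviest of these arcs with source in the $b$th branch receives the label
$$m=1+2^{b-1}(2k-1).\tag{2.2}$$
Every $m\ge2$ is used once, and $m>b$. We add an arc with label $1$, source $0$ and weight $1$. The arc with label $m$ has source $v_m$ and weight $a_m$, and it points to $u_m$.

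Put $d_m=h(u_m)-h(v_m)$. Let $\omega_1,\omega_2,\dots$ be i.i.d. uniform on the unit circle and independent of the above. Define
$$\zeta^M(w)=\det\Bigl(\delta_{mn}-\omega_m\,a_m^{1/\alpha}\,e^{(\Lambda-w)d_m/\alpha}\,\mathbf 1_{\{v_n\preceq u_m\}}\Bigr)_{m,n\le M},\qquad \zeta_\alpha=\lim_{M\to\infty}\zeta^M.\tag{2.3}$$
The existence of the limit is proved in Corollary 4.4.

Expanding in principal minors gives
$$\zeta^M(w)=\sum_{F\subset[M]}c_F(w)\prod_{m\in F}\omega_m,\qquad c_F(w)=c_F(0)e^{-w\ell_F/\alpha},\qquad \ell_F=\sum_{m\in F}d_m,\tag{2.4}$$
with $c_\emptyset=1$. If $F\ne\emptyset$ and $c_F\ne0$, some permutation $\pi$ of $F$ satisfies $v_{\pi(m)}\preceq u_m$ for all $m\in F$. No source is a leaf, so $\ell_F>0$ in this case.

**Lemma 2.3.** *Almost surely, $d_1,d_2,\dots$ are linearly independent over $\mathbb Q$.*

*Proof.* Condition on Steps 1 and 3, and on the processes of Step 2 up to time $R_{m-1}$, where $R_0=0$. This determines $d_1,\dots,d_{m-1}$ and $d_m-R_m$. The conditional law of $R_m$ has no atoms. ∎

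## 3. Relation with the Brunet–Derrida model

Let $\mathcal E_{ij}$ be i.i.d. standard exponential variables, so that the $\xi_{ij}=-\log\mathcal E_{ij}$ are Gumbel. For a fixed probability vector $\eta$, the minimum $\min_j\mathcal E_{ij}/\eta_j$ is standard exponential. It is attained at an independent index of law $\eta$. This is the mechanism behind (1.1).

With frozen disorder, a travelling wave is a vector $\eta$ that is recovered from these minima through (1.1). Such a vector depends on the whole matrix. We therefore construct the wave first and the matrix afterwards.

Let $\mathcal E=(\mathcal E_1,\dots,\mathcal E_N)$ be i.i.d. standard exponential variables, and put
$$\lambda=\sum_i\mathcal E_i^{-1},\qquad\eta_i=\frac1{\lambda\mathcal E_i},\qquad\bar\eta=\max_i\eta_i,\qquad\Lambda_N=\frac\lambda N-L .$$
Given $\mathcal E$, construct $\tau$, $(u_m^N)$ and $f$ as in Section 2.1. Independently, let each vertex $i$ emit arcs whose weights form a Poisson process of intensity $\mathcal E_i\,a^{-2}da$ on $(0,1)$.

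Label these arcs by the rule (2.2), leaving the labels of empty branches unused. Add an arc with label $1$, source $J_0$ and weight $1$. The arc with label $m$ has source $v^N_m$ and weight $a^N_m$, and it points to $u_m^N$.

Put $P_{ij}=1$ if $j=f(i)$. Otherwise, let $P_{ij}\in(0,1)$ be the largest weight of an arc from $i$ to $j$.

**Proposition 3.1.** *The variables $\mathcal E_{ij}:=\mathcal E_i\eta_j/P_{ij}$, $i,j\le N$, are i.i.d. standard exponential. Given $\mathcal E$ and $f$, the $P_{ij}$ with $j\ne f(i)$ are independent, and*
$$\mathbb P(P_{ij}\le a\mid\mathcal E,f)=\exp\bigl(-\mathcal E_i\eta_j(1/a-1)\bigr),\qquad0<a\le1.\tag{3.1}$$

*Proof.* Condition on $\mathcal E$, on $\tau$ and on the weights emitted by each vertex. By Theorem 2.1, the $u_m^N$ are then i.i.d. with law $\eta$. Since $m>b$ in (2.2), the arc with label $m$ is determined by $u_1^N,\dots,u^N_{m-1}$.

Fix finitely many arcs $e$ and vertices $j_e$. The product of $\mathbf 1_{\{e\text{ points to }j_e\}}/\eta_{j_e}$, over those of these arcs whose label is at most $m$, is a bounded martingale in $m$ with mean one. Letting $m\to\infty$ shows that the targets of all the arcs are i.i.d. with law $\eta$. Poisson thinning now gives (3.1) and the independence.

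Equivalently, given $\mathcal E$ and $f$, the differences $\mathcal E_{ij}-\mathcal E_i\eta_j$, $j\ne f(i)$, are i.i.d. standard exponential. Let $k$ be the length of the cycle of $f$. By (2.1) and $\sum_j\eta_j=1$, the joint density of $f$, $\mathcal E$ and $(\mathcal E_{ij})_{j\ne f(i)}$ is
$$k\prod_i\eta_{f(i)}\cdot\exp\Bigl(-\sum_{i,j}\mathcal E_{ij}\Bigr)\quad\text{on the set }\{\mathcal E_{ij}>\mathcal E_i\eta_j\text{ for }j\ne f(i)\}.\tag{3.2}$$

For fixed $f$, we change variables from $(\mathcal E_i)$ to $(\mathcal E_{if(i)})$. We have
$$\log\mathcal E_{if(i)}=\log\mathcal E_i-\log\mathcal E_{f(i)}-\log\lambda .$$
In logarithmic coordinates the Jacobian matrix is $\mathrm{Id}-A+\mathbf 1\eta^{\mathsf T}$, where $A_{ij}=\mathbf 1_{\{j=f(i)\}}$. It fixes $\mathbf 1$ and acts as $\mathrm{Id}-A$ modulo $\mathbf 1$. The non-zero eigenvalues of $A$ are the $k$th roots of unity, so its determinant is $\prod_{\omega^k=1,\,\omega\ne1}(1-\omega)=k$. In the original coordinates the Jacobian is therefore $k\prod_i\eta_{f(i)}$, which is the prefactor in (3.2).

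It remains to check that the matrix $(\mathcal E_{ij})$ determines $f$ and $\mathcal E$. Note that
$$(\lambda\mathcal E_{ij})^{-1}=P_{ij}\,\eta_i/\eta_j .$$
Hence $\lambda$ is the largest geometric mean of the $\mathcal E_{ij}^{-1}$ along a cycle, and only the cycle of $f$ attains it. For $o$ on that cycle, $\eta_i/\eta_o$ is the largest product of the entries of $((\lambda\mathcal E_{jl})^{-1})$ along a path from $i$ to $o$. This determines $\eta$, then $\mathcal E$, and then $f$.

Thus $(\mathcal E_{ij})$ has density $\exp(-\sum\mathcal E_{ij})$ on some subset of $(0,\infty)^{N^2}$, and density zero elsewhere. Its total mass is one, so that subset has full measure. ∎

We now couple $X$ with this model. Let
$$G(y)=\inf\{t\geq0:\mathbb P(|X_{11}|>t)\le1-e^{-y}\}.$$
Put $|X_{ij}|=G(\mathcal E_{ij})$, and draw the phases independently from their conditional law given the modulus. By Proposition 3.1, $X$ has the required law. Let $\mathcal F$ be the $\sigma$-field generated by the construction before the phases are drawn.

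Set $p=1$ if $\alpha<1$ and $p=2$ otherwise, and put $\kappa=p/\alpha>1$. By (1.2), $yG(y)^\alpha-1$ is bounded by a positive power of $y$ near $0$. Also, $G$ is non-increasing. Hence there are $0<\beta<\min(1,\kappa-1)$ and $C<\infty$ with
$$|y^\kappa G(y)^p-1|\le C(y^\beta+y^\kappa),\qquad y>0.\tag{3.3}$$
Define
$$Q_{ij}=(\mathcal E_i\eta_j)^\kappa|X_{ij}|^p,\qquad\text{so that}\qquad|X_{ij}|=Q_{ij}^{1/p}\,(\lambda\eta_i/\eta_j)^{1/\alpha},\tag{3.4}$$
and put $g_i=\mathcal E_i^\beta+\mathcal E_i^\kappa$. By (3.3),
$$|Q_{if(i)}-1|\le C\bar\eta^\beta g_i.\tag{3.5}$$
For $j\ne f(i)$, write $y=\mathcal E_i\eta_j$. Then $Q_{ij}\le P_{ij}^\kappa+Cy^\beta P_{ij}^{\kappa-\beta}+Cy^\kappa$, and the density of the law (3.1) is at most $ya^{-2}$. After increasing $C$, we obtain for $0<\delta\le1$
$$\mathbb E\bigl[Q_{ij}\mathbf 1_{\{P_{ij}\le\delta\}}\bigm|\mathcal E,f\bigr]\le C\bigl(\delta^{\kappa-\beta-1}+\bar\eta^{\kappa-1}\bigr)g_i\eta_j.\tag{3.6}$$

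Finally, put $k_m=1+h(u^N_m)-h(v^N_m)$, and let $\eta_{(1)}\ge\eta_{(2)}\ge\cdots$ be the ranked weights, followed by zeros.

**Lemma 3.2.** *Fix $M$. The following convergences hold jointly in law.*

(a) *$(\Lambda_N,(L\eta_{(i)})_i)\to(\Lambda,(x_i)_i)$ in $\mathbb R\times\ell^2$, and $L\sum_i\eta_ig_i$ tends to a finite constant.*

(b) *For $m,n\le M$, the quantities $R^N_m/L$, $a^N_m$ and $\mathbf 1_{\{v^N_n\preceq u^N_m\}}$ converge to their counterparts in Section 2.2. So do the mutual distances of the points $u^N_m,v^N_n$, divided by $L$. In particular, $k_m/L\to d_m$.*

(c) *If $\theta$ is fixed and $\theta/\pi$ is irrational, then $(e^{\mathrm i\theta k_m})_{m\le M}$ converges to i.i.d. uniform phases, independent of the other limits.*

*Proof.* See Appendix A. ∎

## 4. Proof of Theorem 1.1

A *pattern* is a permutation $\sigma$ of a subset of $[N]$. Its edges are the pairs $(i,\sigma(i))$, and $|\sigma|$ is their number. For a matrix $Z$, put $Z(\sigma)=\prod_iZ_{i\sigma(i)}$. Then
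$$\zeta_N(w)=\sum_\sigma(-1)^{\#\text{cycles of }\sigma}\,z(w)^{|\sigma|}X(\sigma).\tag{4.1}$$

Let $\mathcal G^M$ consist of the edges $(i,\mathrm{parent}(i))$ of $\tau$ and the edges $(v^N_m,u^N_m)$, $m\le M$. Let $\zeta_N^M$ be the part of (4.1) coming from patterns contained in $\mathcal G^M$. For real $s$, put
$$S_N(s)=\sum_{\sigma\ne\emptyset}\bigl|z(s)^{|\sigma|}X(\sigma)\bigr|^p,$$
and let $S_N^M(s)$ be the part of this sum coming from patterns *not* contained in $\mathcal G^M$.

The proof has three steps.

1. We show that $S_N^M(s)$ is small for large $M$, by a first moment bound conditional on $\mathcal E$.
2. We write $\zeta_N^M$ as an $M\times M$ determinant and show that it converges to $\zeta^M$.
3. We let $M\to\infty$.

In the next lemma, $\eta$ is deterministic, $N\ge3$, and $f$ has law (2.1).

**Lemma 4.1.** *Let $Z_{ij}\ge0$ be conditionally independent given $f$. Suppose that, for some numbers $b_i\ge0$,*
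$$\mathbb E[Z_{if(i)}\mid f]\le1+b_i,\qquad\mathbb E[Z_{ij}\mid f]\le b_i\eta_j\quad(j\ne f(i)).$$
*Suppose also that, for some $B\ge1$,*
$$L\sum_i\eta_ib_i\le B,\qquad\sum_i(L\eta_i)^2\le B.\tag{4.2}$$
*Then there is $C_B$, depending only on $B$, such that for every $H\subset[N]$,*
$$\mathbb E\sum_{\sigma\ne\emptyset\text{ avoiding }H}e^{B|\sigma|/L}Z(\sigma)\le C_B\int_0^\infty e^{(C_B-L\eta(H))t}\prod_{i\notin H}(1+tL\eta_i)e^{-tL\eta_i}\,dt.$$

*Proof.* See Appendix B. ∎

Each factor in the last product is at most one. Since $\sum x_i=\infty$, finitely many of them will suffice to overcome $e^{C_Bt}$.

**Proposition 4.2.** *For each $s\in\mathbb R$, the sequence $S_N(s)$ is tight. Moreover, for every $\varepsilon>0$,*
$$\lim_{M\to\infty}\limsup_{N\to\infty}\mathbb P\bigl(S_N^M(s)>\varepsilon\bigr)=0.$$

*Proof.* The ratios $\eta_i/\eta_j$ in (3.4) cancel along cycles, and $\lambda/(NL)=1+\Lambda_N/L$. Hence
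$$\bigl|z(s)^{|\sigma|}X(\sigma)\bigr|^p\le e^{\kappa(\Lambda_N-s)|\sigma|/L}\,Q(\sigma).\tag{4.3}$$

Call $(i,j)$ a *side edge* if $j\ne f(i)$. Given $K\ge2$, put $\delta=K^{-1/(\kappa-\beta-1)}$ and
$$Z_{if(i)}=Q_{if(i)},\qquad Z_{ij}=\bigl(2+K\mathbf 1_{\{P_{ij}\le\delta\}}\bigr)Q_{ij}\quad\text{on side edges.}$$
The event $\{K\bar\eta^{\kappa-1}\le1\}$ has probability tending to one. On it, (3.5) and (3.6) give the moment assumptions of Lemma 4.1, conditionally on $\mathcal E$, with $b_i=6Cg_i$. These numbers do not depend on $K$.

Fix $\varepsilon\in(0,1)$. By Lemma 3.2(a), we can choose $B$ so that (4.2) and $\kappa(\Lambda_N-s)\le B$ hold with probability at least $1-\varepsilon$. Let $H_n$ be the set of the $n$ vertices with the largest $\eta_i$. Since $\sum x_i=\infty$, we can then choose $n$ so that $L\eta(H_n)\ge C_B+1$ with probability at least $1-\varepsilon$ for large $N$.

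Let $\Omega_N$ be the intersection of these three events. On $\Omega_N$, Lemma 4.1 with $H=\emptyset$ gives
$$\mathbb E\Bigl[\sum_{\sigma\ne\emptyset}e^{B|\sigma|/L}Z(\sigma)\Bigm|\mathcal E\Bigr]\le C_B\int_0^\infty e^{-t}(1+Bt)^n\,dt=:C_1,\tag{4.4}$$
and $C_1$ does not depend on $K$. As $Z\ge Q$, this proves tightness.

For the second assertion, we consider three classes of patterns.

*Patterns with more than $\log_2K$ side edges, or with a side edge satisfying $P_{ij}\le\delta$.* These have $Z(\sigma)\ge KQ(\sigma)$. On $\Omega_N$, their contribution to $S_N(s)$ has conditional mean at most $C_1/K$. We fix $K\ge C_1/\varepsilon^2$. Then the probability that $\Omega_N$ holds and this contribution exceeds $\varepsilon$ is at most $\varepsilon$.

*Patterns with a cycle avoiding $H_{n'}$, where $n'\ge n$.* Their contribution is at most $(1+S_N(s))S'$, where $S'$ is the contribution of the non-empty patterns avoiding $H_{n'}$. On $\Omega_N$, Lemma 4.1 gives
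$$\mathbb E[S'\mid\mathcal E]\le \frac{C_B}{L\eta(H_{n'})-C_B}.$$
Use $\sum x_i=\infty$ and the tightness of $S_N(s)$. We can fix $n'$ so that, for large $N$, the probability that $\Omega_N$ holds and this contribution exceeds $\varepsilon$ is at most $\varepsilon$.

*The remaining patterns.* Let $m_0$ be the largest index of a branch that meets $H_{n'}$. The sequence $(J_k)$ visits all of $H_{n'}$ within a time of order $L$. The conditional mean number of repeats before time $TL$ is at most $(T+1)^2\sum(L\eta_i)^2$. Hence $m_0$ is tight.

Inductively, let $m_{j+1}$ be the maximum of $m_j$ and of the labels of all arcs of weight greater than $\delta$ with source in the first $m_j$ branches. Each $m_j$ is tight by Lemma 3.2(b), because in the limit the ranked weights on any branch decrease to zero.

Follow a cycle of a remaining pattern, starting from a vertex of $H_{n'}$. An edge $(i,f(i))$ belongs to $\mathcal G^1$ and never increases the branch index. A side edge is carried by an arc of weight greater than $\delta$, and the arc with label $m$ ends in the first $m$ branches. There are at most $\log_2K$ side edges. So the pattern lies in $\mathcal G^M$ whenever $M\ge m_{\lceil\log_2K\rceil}$, which has probability at least $1-\varepsilon$ for large $M$.

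Altogether, $\limsup_N\mathbb P(S_N^M(s)>2\varepsilon)\le5\varepsilon$ for all large $M$. ∎

**Proposition 4.3.** *Let $\theta$ be uniform, or as in case (ii) of Theorem 1.1. For fixed $M$ and real $s$, we have the convergences in law*
$$\zeta_N^M\to\zeta^M\ \text{ locally uniformly},\qquad S_N(s)-S_N^M(s)\to\sum_{\emptyset\ne F\subset[M]}|c_F(s)|^p.$$

*Proof.* We drop the superscript $N$ from the vertices. With probability tending to one, the first $M$ branches are non-empty, and we work on this event. Then $u_m$ lies in the $m$th branch, and $v_m$ lies in an earlier branch if $m\ge2$. So the edges $(v_m,u_m)$, $m\le M$, are distinct and are not edges of $\tau$. A heavier arc with source $v_m$ has a smaller label, hence a different target. Therefore $P_{v_mu_m}=a_m^N$.

The conditional mean of $\sum_{k\le TL}g_{J_k}$ is at most $(TL+1)\sum\eta_ig_i$. By Lemma 3.2, the sum of the $g_i$ over the first $M$ branches is thus tight, while $\bar\eta\to0$ in probability. By (3.5), the sum of $|Q_{if(i)}-1|$ over these branches tends to zero in probability. Also $\mathcal E_{v_mu_m}\le g_{v_m}\bar\eta/a_m^N\to0$, so (3.3) gives $Q_{v_mu_m}/(a^N_m)^\kappa\to1$.

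Let $\Pi(v)$ be the product of the entries of $X$ along the path of $\tau$ from $v$ to the root. With probability tending to one, $\Pi$ does not vanish on the first $M$ branches. By (3.4) and telescoping,
$$X_{v_mu_m}\frac{\Pi(u_m)}{\Pi(v_m)}=\chi_m\bigl(a_m^N\lambda^{k_m}\bigr)^{1/\alpha}(1+o_{\mathbb P}(1)),\tag{4.5}$$
where $\chi_m$ is the phase of the left-hand side.

Let $X^\tau$ be the matrix that keeps only the entries of $X$ on the edges of $\tau$. It is nilpotent, so $\det(\mathrm{Id}-zX^\tau)=1$. For $u,v$ in the first $M$ branches,
$$\bigl[(\mathrm{Id}-zX^\tau)^{-1}\bigr]_{uv}=\mathbf 1_{\{v\preceq u\}}\,z^{h(u)-h(v)}\,\Pi(u)/\Pi(v).$$
The restriction of $X$ to $\mathcal G^M$ is $X^\tau$ plus $M$ matrices of rank one. Sylvester's determinant identity, followed by conjugation with the diagonal matrix $(z^{h(v_m)}\Pi(v_m))_{m\le M}$, gives
$$\zeta_N^M(w)=\det\Bigl(\delta_{mn}-z(w)^{k_m}X_{v_mu_m}\frac{\Pi(u_m)}{\Pi(v_m)}\,\mathbf 1_{\{v_n\preceq u_m\}}\Bigr)_{m,n\le M}.\tag{4.6}$$
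By (4.5), the factor in front of the indicator equals
$$\omega_m^N\,(a_m^N)^{1/\alpha}\,(1+\Lambda_N/L)^{k_m/\alpha}\,e^{-wk_m/(\alpha L)}\,(1+o_{\mathbb P}(1)),\qquad\omega_m^N=\chi_me^{-\mathrm i\theta k_m}.$$
The error does not depend on $w$. In view of Lemma 3.2, it remains to identify the limit of the phases.

Suppose that $\theta$ is uniform, and let $(n_m)\in\mathbb Z^M$ be non-zero. The average over $\theta$ of $\prod(\omega_m^N)^{n_m}$ vanishes unless $\sum n_mk_m=0$. By Lemmas 2.3 and 3.2(b), the probability of this equality tends to zero. Hence the $\omega_m^N$ converge to i.i.d. uniform phases, independent of the other limits.

In case (ii), given $\mathcal F$, the $\chi_m$ are either independent uniform signs or all equal to one. Lemma 3.2(c) then gives the same conclusion. This proves the first convergence.

In the expansion of (4.6) in principal minors, the term indexed by $F$ collects the patterns whose edges outside $\tau$ are exactly $(v_m,u_m)$, $m\in F$. There is at most one such pattern, since the difference of two would be a non-zero circulation supported on a tree. So $S_N(s)-S_N^M(s)$ is the sum over $F\ne\emptyset$ of the $p$th powers of the moduli of these terms. The second convergence follows. ∎

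**Corollary 4.4.** *Almost surely, $\sum_F|c_F(s)|^p<\infty$ for every real $s$, and $\sum_{F\ne\emptyset}|c_F(s)|^p\to0$ as $s\to\infty$. The limit in (2.3) exists locally uniformly in probability, and a.s. $\zeta_\alpha\not\equiv0$.*

*Proof.* By Propositions 4.2 and 4.3, the increasing sequence $\sum_{F\subset[M]}|c_F(s)|^p$ is tight in $M$, so its limit is finite a.s. Every non-zero term with $F\ne\emptyset$ decreases to zero in $s$, because $\ell_F>0$. This proves the first two assertions, which then also hold with exponent $2$.

Write $\mathbb E_\omega$ for the average over the phases only. The terms of (2.4) are orthogonal under $\mathbb E_\omega$. Any entire function $\psi$ satisfies
$$\sup_{|w|\le A-1}|\psi(w)|^2\le\frac1\pi\int_{|w|\le A}|\psi|^2.\tag{4.7}$$
Hence $(\zeta^M)$ is Cauchy in $\mathbb E_\omega$-mean square for the uniform norm on every disc. Finally, $\mathbb E_\omega|\zeta_\alpha(s)-1|^2\to0$ as $s\to\infty$, so $\zeta_\alpha\not\equiv0$ a.s. ∎

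*Proof of Theorem 1.1.* In case (i), the law of $e^{-\mathrm i\theta}X$ does not depend on $\theta$, so this case reduces to a uniform angle.

Let $|w|\le A$. If $\alpha<1$, then $|\zeta_N(w)-\zeta_N^M(w)|\le S_N^M(-A)$. If $\alpha\ge1$, then by (1.3) the entries are independent and centered given $\mathcal F$. The monomials $X(\sigma)$ are therefore conditionally orthogonal, and
$$\mathbb E\bigl[|\zeta_N(w)-\zeta_N^M(w)|^2\bigm|\mathcal F,\theta\bigr]\le S_N^M(-A).$$
In both cases, Proposition 4.2 and (4.7) give
$$\lim_{M\to\infty}\limsup_{N\to\infty}\mathbb P\Bigl(\sup_{|w|\le A-1}|\zeta_N(w)-\zeta_N^M(w)|>\varepsilon\Bigr)=0.$$
Proposition 4.3, Corollary 4.4 and the usual approximation theorem [3, Theorem 3.2] now yield $\zeta_N\to\zeta_\alpha$ in law.

Since $\zeta_\alpha\not\equiv0$, Hurwitz's theorem shows that the zeros of $\zeta_N$ converge vaguely in law to $\Xi_\alpha$. On bounded sets, the points of $\Xi_N$ correspond to these zeros through $w\mapsto\alpha L(e^{w/(\alpha L)}-1)$. This map tends to the identity locally uniformly, so $\Xi_N\to\Xi_\alpha$. ∎

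## 5. Proof of Theorem 1.2

### 5.1. Parts (a) and (c)

For large $N$ we have $L+s\ge Le^{(s-1)/L}$. Each eigenvalue counted by $n_N(s)$ then satisfies $|\mu\,z(s-2)|\ge e^{1/(\alpha L)}$. By Jensen's formula,
$$\frac{n_N(s)}{\alpha L}\le\int_0^{2\pi}\log|\zeta_N(s-2)|\,\frac{d\theta}{2\pi}\le\int_0^{2\pi}|\zeta_N(s-2)-1|\,\frac{d\theta}{2\pi}.$$
As in the last proof, the mean of the right-hand side given $\mathcal F$ is at most $S_N(s-2)^{1/p}$. This is tight.

For $s\ge0$, we have $S_N(s)\le S_N^M(0)+\bigl(S_N(s)-S_N^M(s)\bigr)$. Let $N\to\infty$, then $s\to\infty$, then $M\to\infty$. By Propositions 4.2 and 4.3 and Corollary 4.4, both terms tend to zero in probability. This proves (a).

If $\alpha<1$, then $p=1$. By Corollary 4.4, the Dirichlet series (2.4), extended to all finite $F$, converges absolutely everywhere. Its sum tends to $1$ as $\operatorname{Re}w\to\infty$, uniformly in $\operatorname{Im}w$. This proves (c).

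### 5.2. Parts (b) and (d)

Condition on Steps 1–4 of Section 2.2. Replacing $w$ by $w+\mathrm it$ amounts to replacing each $\omega_m$ by $\omega_me^{-\mathrm itd_m/\alpha}$. This flow preserves the law of the phases, which gives the invariance in (b). It is ergodic by Lemma 2.3.

To find zeros we use the mean of $\log|\zeta_\alpha|$, as in the classical theory of almost periodic functions [15].

**Lemma 5.1.** *Let $E$ be a finite set of labels of arcs with a common source $v$, such that $v\preceq u_m$ for all $m\in E$. Suppose that*
$$\sum_{m\in E}a_m^{1/\alpha}e^{(\Lambda-s)d_m/\alpha}>1.$$
*Then, for almost every choice of the phases, $\zeta_\alpha$ has infinitely many zeros in $\{\operatorname{Re}w>s\}$.*

*Proof.* For real $t$, put $\phi(t)=\mathbb E_\omega\log|\zeta_\alpha(t)|$ and
$$U(t)=\sum_{m\in E}\omega_ma_m^{1/\alpha}e^{(\Lambda-t)d_m/\alpha}.$$
By subharmonicity, $\mathbb E_\omega\log|\zeta^M(t)|$ does not increase when some of the $\omega_m$ are replaced by $0$. Take $M\ge\max E$ and do this for all $m\notin E$. The remaining matrix of indicators has all entries equal to one, so the determinant becomes $1-U(t)$.

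Since $\zeta^M(t)\to\zeta_\alpha(t)$ in $\mathbb E_\omega$-mean square, the reverse Fatou lemma gives
$$\phi(t)\ge\mathbb E_\omega\log|1-U(t)|=\mathbb E_\omega\log_+|U(t)|\ge0.$$
The equality uses the rotation invariance of $U(t)$. By the hypothesis, $\phi(t)>0$ for $t$ slightly larger than $s$. Also, $\phi(t)\le\mathbb E_\omega|\zeta_\alpha(t)-1|\to0$ as $t\to\infty$. Since $\phi\ge0$, the function $\mathbb E_\omega\bigl|\log|\zeta_\alpha|\bigr|$ is at most $2\,\mathbb E_\omega\log_+|\zeta_\alpha|$, which is locally bounded.

Suppose that a.s. there were no zeros in the half-plane. By Fubini's theorem, $\phi(\operatorname{Re}w)$ would have the mean value property there. Then $\phi$ would be affine on $(s,\infty)$, hence zero, which is a contradiction. So zeros exist with positive probability, and the ergodic theorem gives infinitely many a.s. ∎

The set $E=\{1\}$ satisfies the hypothesis for every $s<\Lambda$, since $a_1=1$ and $d_1=R_1>0$. This completes the proof of (b).

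Now let $\alpha\ge1$. For $m\ge2$, let $t_m\in[0,R_1]$ be the point at which the path from $u_m$ to the root enters the first branch. By Theorem 2.1 and Lemma 3.2(b), the pairs $(t_m,h(u_m))$, $m\ge2$, are exchangeable given $R_1$. By de Finetti's theorem, there is a random measure $\pi$ such that they are i.i.d. with law $\pi$ given $(R_1,\pi)$.

Step 3 is independent of the tree, so we may condition on it as well. Fix one of its sources $v\in(0,R_1)$. The weights and labels of the arcs from $v$ are now determined.

Since $\sum x_i=\infty$, the first points of the processes in Step 2 are dense, and a branch is attached to each of them. Hence a.s. some $t_m$ exceeds $v$. It follows that a.s. $\pi\bigl((v,R_1]\times[0,T]\bigr)>0$ for some $T$.

Retain the arcs from $v$ for which $t_m>v$ and $h(u_m)\le T$. Each is retained independently with the same positive probability. The weights of the arcs from $v$ have infinite sum, because $\int_0^1a\cdot a^{-2}da=\infty$. So the retained weights also have infinite sum a.s.

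For a retained arc, we have $v\preceq u_m$, $0<d_m\le T$ and $a_m^{1/\alpha}\ge a_m$. Thus Lemma 5.1 applies for every $s$, and the real parts of the zeros are unbounded above.

By Theorem 1.1, for every $s>0$, the process $\Xi_N$ has a point with real part greater than $s$ with probability tending to one. On that event,
$$\rho(X)^\alpha/N\ge L\bigl(1+s/(\alpha L)\bigr)^\alpha\ge L+s .$$
This proves (d). ∎

## Appendix A: Proof of Lemma 3.2

(a) Put $Y_i=1/\mathcal E_i$. The points $N\mathcal E_i$ converge to a Poisson process of rate one, so the ranked values of $Y_i/N$ converge to $(x_i)$. For $\varepsilon>0$,
$$\mathbb E[Y_1;Y_1\le\varepsilon N]=\int_{1/(\varepsilon N)}^\infty\frac{e^{-y}}y\,dy=L+\log\varepsilon-\gamma+o(1),\qquad\mathbb E[Y_1^2;Y_1\le\varepsilon N]\le\varepsilon N.$$
So the terms with $Y_i\le\varepsilon N$ contribute to $\lambda/N$ a variable with this mean and with variance at most $\varepsilon$. They contribute at most $\varepsilon$ to the mean of $\sum(Y_i/N)^2$.

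Letting $N\to\infty$ and then $\varepsilon\to0$ gives the joint convergence of $\Lambda_N$ and of the ranked $Y_i/N$ in $\ell^2$. In particular, $\lambda/(NL)\to1$. Since $L\eta_i=(NL/\lambda)\,Y_i/N$, the first assertion follows. The law of large numbers gives $L\sum\eta_ig_i\to\Gamma(\beta)+\Gamma(\kappa)$.

(b) By Skorokhod's representation, assume that the convergences in (a), and that of the empirical measure of $\mathcal E$, hold a.s. Condition on $\mathcal E$, and number the vertices so that $\eta$ is decreasing. For each $\varepsilon>0$,
$$L\sum_i\eta_i\delta_{\mathcal E_i}\to y^{-1}e^{-y}dy\quad\text{weakly on }(\varepsilon,\infty).$$

Fix $n$ and $\varepsilon$. For large $N$, the sets $\{1\},\dots,\{n\}$ and $\{i:\mathcal E_i>\varepsilon\}$ are disjoint. Record the times $k/L$ at which $J_k$ visits each of them, and mark the visits to the last set by $\mathcal E_{J_k}$. The $J_k$ are i.i.d., so these point processes converge to independent Poisson processes. The limits are the first $n$ processes of Step 2 and the part $\{y>\varepsilon\}$ of the process in Step 3.

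Up to time $TL$, these processes can miss two kinds of events.

- A vertex $i>n$ is visited twice. The limit superior of this probability is at most $T^2\sum_{i>n}x_i^2$.
- A visited vertex with $\mathcal E_i\le\varepsilon$ emits a Poisson arc of weight greater than $\delta$. This has probability at most $(TL+1)\delta^{-1}\sum_i\eta_i\mathcal E_i\mathbf 1_{\{\mathcal E_i\le\varepsilon\}}$, whose limit is at most $T\varepsilon/\delta$.

Choose $T$ and $\delta$ so that, in the limit, $R_M<T$ and $\min_{m\le M}a_m>\delta$ with probability close to one. Then choose $n$ large and $\varepsilon$ small. Given their marks, distinct vertices emit arcs independently, by the same rule as in Step 3. The limiting weights have no ties.

We obtain the joint convergence of the weights $a^N_m$, $m\le M$, and of the following times divided by $L$: the first $M$ repeats, the first visits to the repeated vertices, and the first visits to the sources $v^N_m$.

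Two of the limiting times coincide only when they are the same Poisson point, and then the discrete times also coincide for large $N$. So the relative order of these times, with its ties, converges too. This order determines the ancestral relations. Given the order, each distance is a fixed integer combination of the times, plus a fixed constant in the discrete case. This proves (b).

(c) Give the visit at time $k$ the additional mark $e^{\mathrm i\theta k}$. By Weyl's equidistribution theorem, the Poisson convergence in (b) holds with i.i.d. uniform marks on the circle.

Given the order of the times, $k_m$ equals $R_m^N$ plus an integer combination of $1$, of $R_1^N,\dots,R_{m-1}^N$, and of first-visit times. Condition on the limiting processes and on the marks of the first visits. The marks of the $M$ repeats are still i.i.d. uniform. The resulting triangular transformation of the torus preserves Haar measure, which proves (c). ∎

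## Appendix B: Proof of Lemma 4.1

Fix a permutation $\sigma$ of a set $V$ of size $k\ge1$. Decomposing according to the set on which $f$ and $\sigma$ agree gives
$$\mathbb E Z(\sigma)\le\sum_{D\subset V}\mathbb P(f=\sigma\text{ on }D)\prod_{i\in D}(1+b_i)\prod_{i\in V\setminus D}b_i\eta_{\sigma(i)}.$$
After inserting Lemma 2.2, the sum factorizes over the cycles of $\sigma$:
$$\mathbb E Z(\sigma)\le\prod_{i\in V}\eta_i\ \prod_{\mathcal C}\Bigl[\prod_{i\in\mathcal C}(1+2b_i)-\prod_{i\in\mathcal C}(1+b_i)+|\mathcal C|\,\eta(\mathcal C)\prod_{i\in\mathcal C}(1+2b_i)\Bigr].$$
Put $q_i=b_i+L\eta_i(1+2b_i)$. Since $|\mathcal C|\le Le^{|\mathcal C|/L}$, the bracket is at most
$$e^{|\mathcal C|/L}\sum_{i\in\mathcal C}q_i\prod_{l\in\mathcal C\setminus\{i\}}(1+2b_l).$$

Expanding the product over cycles selects one vertex in each cycle. Fix a set $W\subset V$ of $j\ge1$ selected vertices. The number of permutations of $V$ with exactly one vertex of $W$ in each cycle is $j(j+1)\cdots(k-1)\le(k-1)!$. Summing over the permutations of $V$, we get
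$$\begin{aligned}\sum_\sigma\mathbb E Z(\sigma)&\le e^{k/L}(k-1)!\prod_{i\in V}\eta_i\sum_{\emptyset\ne W\subset V}\ \prod_{i\in W}q_i\prod_{l\in V\setminus W}(1+2b_l)\\&\le e^{k/L}(k-1)!\sum_{i\in V}\eta_iq_i\prod_{l\in V\setminus\{i\}}\eta_l(1+2b_l+q_l).\end{aligned}$$

Put $y_l=e^{(B+1)/L}\eta_l(1+2b_l+q_l)$, so that $y_l\ge\eta_l$. Multiply by $e^{Bk/L}$, sum over $V\subset[N]\setminus H$, and use
$$(k-1)!=L\int_0^\infty(Lt)^{k-1}e^{-Lt}\,dt .$$
The expectation in the lemma is then at most
$$e^{(B+1)/L}\Bigl(L\sum_i\eta_iq_i\Bigr)\int_0^\infty e^{-Lt}\prod_{l\notin H}(1+tLy_l)\,dt.$$

By (4.2), $L\sum\eta_iq_i\le2B+2B^{3/2}$. So we can choose $C_B$ such that the prefactor is at most $C_B$ and $L\sum_ly_l\le L+C_B$. Then
$$e^{-Lt}\le e^{C_Bt}\prod_{l\le N}e^{-tLy_l}.$$
The functions $e^{-x}$ and $(1+x)e^{-x}$ decrease on $[0,\infty)$. We may therefore replace each $y_l$ by $\eta_l$, which gives the stated bound. ∎
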